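# Fourier coefficients of Siegel cusp forms: new bounds in every degree

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $F(Z)=\sum_{T>0}a(T)e(\operatorname{tr}TZ)$ be a cusp form of integral weight $k$ for $\Gamma=\mathrm{Sp}_n(\mathbb Z)\subset \mathrm{GL}_{2n}(\mathbb Z)$, with $n\ge2$. Let $\delta_n$ be the supremum of those $\delta$ for which
$$a(T)\ll_F(\det T)^{k/2-\delta}$$
holds for all such $F$. Hecke's argument gives $\delta_n\ge 0$. On the other hand $\delta_n\le (n+1)/4$, because $\sum |a(T)|^2(\det T)^{-s}$, summed over $\mathrm{GL}_n(\mathbb Z)$-classes, has abscissa of convergence $k$ when $F\neq0$ [BR]. Resnikoff and Saldaña [RS] conjectured the exponent $(n+1)/4$, although certain lifts are now known to be exceptions.

**Previous results.** The best published exponents are as follows (see [Bri]; for the present state of degree two see [A] and [PPSS, §1.4]).

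- For $n=2$, Kohnen [Ko] obtained $13/36$, from the bound $a(T)\ll(\min T)^{5/18}(\det T)^{k/2-1/2+\varepsilon}$. Assing [A] improved this bound for fundamental $T$ with small minimum.
- For $n=3$, Breulmann obtained $1/4$ (see [Bri]).
- For $n\ge4$ and $k>n+1$, Böcherer and Kohnen [BK] obtained $\frac1{2n}+(1-\frac1n)\alpha_n$, where $\alpha_n^{-1}=4(n-1)+4\lfloor\frac{n-1}2\rfloor+\frac2{n+2}$.

These exponents tend to $0$ as $n\to\infty$, whereas the conjectured exponent grows linearly. We improve the exponent in every degree and prove linear growth.

**Theorem 1.** For every $n\ge2$,
$$a(T)\ll_{F,\varepsilon}(\det T)^{\frac k2-\frac12+\frac1{4n}+\varepsilon}.$$
For $n\ne3$ one has, more precisely, $a(T)\ll_{F,\varepsilon}(\min T)^{1/4}(\det T)^{k/2-1/2+\varepsilon}$. For every $n\geq 2$, the Fourier–Jacobi coefficient $f_m$ of index $m\in\mathbb N$ has Petersson norm $\|f_m\|\ll_{F,\varepsilon} m^{k/2-1/4+\varepsilon}$.

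In degree two the best previous bound for $\|f_m\|$ was $m^{k/2-2/9+\varepsilon}$ ([Ko]; see [A]).

**Theorem 2.** For every $n\ge2$,
$$a(T)\ll_{F,\varepsilon}(\det T)^{\frac k2-\frac{n(n+1)}{20(3n+1)}+\varepsilon}.$$
Consequently $n/60<\delta_n\le(n+1)/4$, so $\delta_n$ has exact order $n$.

| degree | 2 | 3 | 4 | $n\to\infty$ |
|---|---|---|---|---|
| previous exponent | $13/36$ | $1/4$ | $67/392$ | $\sim 2/(3n)$ |
| this paper | $3/8$ | $5/12$ | $7/16$ | $>n/60$ |

We do not determine the exact value of $\delta_n$.

**Method.** Dickson [Di], following Kitaoka [Ki], estimated Fourier coefficients of degree two Poincaré series on $\Gamma_0(q)$ uniformly in the level, by sorting the cosets according to the rank and elementary divisors of the block $C$. He used this to prove equidistribution of Satake parameters.

For Theorem 2 we prove a level-uniform estimate of this kind in every degree. We apply it to the single form $F$, viewed at an artificially large level, as Iwaniec [I] did in half-integral weight.

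For Theorem 1 we use Poincaré series one row of $T$ at a time, refining the Fourier–Jacobi approach of [Ko, BK]. The terms of modulus $c$ then form a matrix coefficient of a finite Jacobi group modulo $c$.

**Notation.** Write $M[U]=U^tMU$. Since $|a(T[U])|=|a(T)|$ for $U\in \mathrm{GL}_n(\mathbb Z)$, we assume that $T$ is Minkowski reduced, with diagonal $t_1\le\dots\le t_n$. Then
$$t_1=\min T,\qquad T\asymp\operatorname{diag}(t_i),\qquad d:=\det T\asymp t_1\cdots t_n.$$
Put $R_i=t_i^{1/2}$ and $b(T)=a(T)d^{-k/2}$, and let $T_j$ be the leading $j\times j$ block of $T$. Implied constants may depend on $F$ and $\varepsilon$. We write $X\lesssim Y$ if $X\ll d^\varepsilon Y$ for every $\varepsilon>0$.

## 2. Lattices and frames

Give the space $\mathbb R^{2n}$ of row vectors its standard norm and symplectic form $\langle\,,\rangle$. The symbol $\perp$ refers to the symplectic form. Let $G=\mathrm{Sp}_n(\mathbb R)$, and identify $\mathcal X=\Gamma\backslash G$ with the space of self-dual lattices $\Lambda=\mathbb Z^{2n}g$. For $g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ put
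$$\varphi(\Lambda)=\det(Ci+D)^{-k}F(g\cdot i1_n).$$
This function is bounded, since $F$ is cuspidal.

A *$j$-frame* is a tuple $(\Lambda;\mathbf w)$, where $\mathbf w=(w_1,\dots,w_j)$ is part of a basis of $\Lambda$ and all $\langle w_i,w_l\rangle$ vanish. For $S\in\mathrm{Sym}_j(\mathbb R)$ define the symplectic map
$$u_{\mathbf w}(S):x\mapsto x+\sum_{i,l}S_{il}\langle x,w_i\rangle w_l .$$
It fixes $\mathbf w^\perp$ pointwise, and it preserves $\Lambda$ when $S$ is integral. Put $\varphi_0=\varphi$ and
$$\varphi_j(\Lambda;\mathbf w)=\int_{\mathrm{Sym}_j(\mathbb R/\mathbb Z)}\varphi(u_{\mathbf w}(S)\Lambda)\,e(-\operatorname{tr}T_jS)\,dS .$$
Then $\varphi_j\ll1$, and
$$\varphi_j(u_{\mathbf w}(S)\Lambda;\mathbf w)=e(\operatorname{tr}T_jS)\,\varphi_j(\Lambda;\mathbf w).\tag{1}$$

We give any set of tuples $(\Lambda;x_1,\dots,x_l)$ with $x_i\in\Lambda$ the measure $\int_{\mathcal X}\sum_{x_1,\dots,x_l}$. We use two standard facts.

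**(M1)** *A $G$-equivariant bijection of a $G$-stable set of tuples preserves the measure.* Indeed, the set is a countable union of $G$-orbits, and each orbit carries the quotient of one fixed bi-invariant Haar measure by a discrete stabilizer.

**(M2)** *For functions $\Psi\geq0$,*
$$\int_{j\text{-frames}}\Psi(\mathbf w)=c_{n,j}\int\Psi(\mathbf w)\prod_{i=1}^j\frac{dw_i}{|w_1\wedge\dots\wedge w_{i-1}|},$$
*where $c_{n,j}>0$ and $dw_i$ is Euclidean measure on $(w_1,\dots,w_{i-1})^\perp$.* This is Siegel's mean value formula. Both sides are invariant Radon measures on the homogeneous space of independent isotropic $j$-tuples.

Let $w_i^*$ be the Gram–Schmidt vectors of $\mathbf w$. Call a frame *admissible* if $R_i\le|w_i^*|\le|w_i|\le2R_i$ for all $i$. By (M2), the admissible $j$-frames have measure $\asymp V_1\cdots V_j$, where
$$V_j=\frac{R_j^{2n-j+1}}{R_1\cdots R_{j-1}}=\frac{t_j^{\,n-j+1}}{\theta_j},\qquad \theta_j=\prod_{i<j}\frac{R_i}{R_j}\le1 .$$

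Let $\mathcal F_0=\mathcal X$, and let $\mathcal F_1$ be the set of admissible 1-frames. For $j\ge2$ let $\mathcal F_j$ be the set of $j$-frames that extend to an admissible $n$-frame. These sets are stable under $\Lambda\mapsto u_{\mathbf w}(S)\Lambda$. Deleting the last vector maps $\mathcal F_j$ into $\mathcal F_{j-1}$. Put
$$M_j=\frac1{V_1\cdots V_j}\int_{\mathcal F_j}|\varphi_j|^2 .$$

An $n$-frame consists of the last $n$ rows of some $g$ with $\Lambda=\mathbb Z^{2n}g$. If $g\cdot i1_n=X+iY$, then $Y^{-1}$ is the Gram matrix of $\mathbf w$, and $u_{\mathbf w}(S)$ replaces $X$ by $X+S$. Hence
$$|\varphi_n|=|a(T)|(\det Y)^{k/2}e^{-2\pi\operatorname{tr}TY}.$$
For admissible frames we have $Y^{-1}\asymp T$, so
$$|b(T)|^2\asymp M_n,\qquad M_0\ll1.\tag{2}$$

Each $j$-frame has a quotient lattice $\Lambda_{\mathbf w}=(\Lambda\cap\mathbf w^\perp)/\mathbb Z\mathbf w$, which we give the quotient norm. It is self-dual of rank $2(n-j)$, and it does not change when $u_{\mathbf w}(S)$ is applied to $\Lambda$.

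We will also use the following elementary bound. If a lattice has a basis with Gram–Schmidt lengths $\rho_i$, then any ball of radius $R$ contains $\ll\prod(1+R/\rho_i)$ of its points.

## 3. A finite Jacobi group

Take a symplectic basis of $\mathbb Z^{2j}$ containing isotropic vectors $\mathbf v=(v_1,\dots,v_{j-1})$ and two vectors $w,w'\in\mathbf v^\perp$ with $\langle w,w'\rangle=1$. Let $H_j\subset\mathrm{Sp}_j(\mathbb Z)$ be the pointwise stabilizer of $\mathbf v$. For $x\in\mathbb Z^{j-1}$ put
$$\alpha(x)=u_{\mathbf v,w}\begin{pmatrix}0&x\\x^t&0\end{pmatrix},\qquad \beta(x)=u_{\mathbf v,w'}\begin{pmatrix}0&x\\x^t&0\end{pmatrix}.$$
Every element of $H_j$ is uniquely a product
$$\gamma\,\alpha(x)\beta(y)u_{\mathbf v}(S),\tag{3}$$
where $\gamma\in\mathrm{SL}_2(\mathbb Z)$ acts on the span of $w,w'$. The same holds over $\mathbb Z/c$. The elements $u_{\mathbf v}(S)$ are central, and the commutator of $\alpha(x)$ and $\beta(y)$ is $u_{\mathbf v}(\pm(xy^t+yx^t))$. The group $H_j$ is generated by the elements $u_{\mathbf v,w}(S)$ and $u_{\mathbf v,w'}(S)$.

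Let $\Delta=6\prod_{i\le n}\det(2T_i)$. For $c\ne0$ write $|c|=c_0c_1c_2$ with pairwise coprime factors, where $c_0$ is the part composed of primes dividing $\Delta$, $c_1$ is squarefree, and $c_2$ is squarefull. Let $\omega(c_1)$ be the number of prime factors of $c_1$, and put
$$\kappa_j(c)=2^{\omega(c_1)}c_1^{-j/2}c_2^{-(j-1)/2},\qquad\kappa_j(0)=1.$$

**Lemma 3.** Let $c\neq 0$, and let $\psi$ be a primitive additive character modulo $c$. In a unitary representation of $H_j(\mathbb Z/c)$, suppose that
$$u_{\mathbf v,w}(S)f=\psi(\operatorname{tr}T_jS)f,\qquad u_{\mathbf v,w'}(S)f'=\psi(\operatorname{tr}T_jS)f'$$
for all $S$. Then $|(f,f')|\le\kappa_j(c)\|f\|\|f'\|$.

*Proof.* We must bound $\|\Pi\Pi'\|$, where $\Pi,\Pi'$ are the orthogonal projections onto the two eigenspaces. We may assume that the representation is irreducible and that $u_{\mathbf v}(S)$ acts by $\psi(\operatorname{tr}MS)$, where $M=T_{j-1}$. By the Chinese remainder theorem, the representation and both projections are tensor products over prime powers. So let $c=p^a$. If $p\mid\Delta$ there is nothing to prove. Assume $p\nmid\Delta$.

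Let $P\ge\Pi$ and $P'\ge\Pi'$ be the corresponding eigenprojections for the smaller groups $\{\alpha(x)\}$ and $\{\beta(y)\}$. Since $2M$ is invertible modulo $p$, the commutator relation gives $P\beta(y)P=0$ for $y\not\equiv0 \pmod c$. Now $P'$ is an average of the $c^{j-1}$ operators $\beta(y)$ against a character. Therefore $PP'P=c^{-(j-1)}P$, and
$$\|\Pi\Pi'\|\le\|PP'\|\le c^{-(j-1)/2}.\tag{4}$$

It remains to gain a further factor $2p^{-1/2}$ when $c=p$.

First let $j=1$, so that the group is $\mathrm{SL}_2(\mathbb F_p)$. We treat arbitrary nontrivial characters of the upper and lower unipotent subgroups. By inducing and decomposing, we may pass to an irreducible representation of $\mathrm{GL}_2(\mathbb F_p)$. If the two eigenspaces are nonzero, they are lines, spanned by a diagonal and an antidiagonal translate of the Whittaker vector. So $\|\Pi\Pi'\|$ is the absolute value of the normalized Bessel function at an antidiagonal matrix. By [PS] (see also [Z]) this equals
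$$\frac1p\Big|\sum_{z\in E,\ \mathrm{Nm}\,z=m}\chi(z)\psi(\operatorname{Tr}z)\Big|,$$
where $E$ is $\mathbb F_p\times\mathbb F_p$ or $\mathbb F_{p^2}$, $\chi$ is a character of $E^\times$, and $m\ne0$. The sum has absolute value at most $2\sqrt p$ by the Weil–Deligne bound [De, Ka].

Now let $j\ge2$. By the Stone–von Neumann theorem the representation is $W\otimes\sigma$. Here $W$ is the Schrödinger–Weil representation on $\mathbb C[\mathbb F_p^{j-1}]$ attached to $M$, and $\sigma$ is a representation of $\mathrm{SL}_2(\mathbb F_p)$. On the basis vector of $W$ indexed by $\xi$, the element $u_{\mathbf v,w}(S)$ acts by $\psi(\operatorname{tr}M_\xi S)$, where
$$M_\xi=\begin{pmatrix}M&M\xi\\ \xi^tM&M[\xi]\end{pmatrix}.$$
There is a unique pair $(\xi,m)$ with $T_j\equiv M_\xi+\operatorname{diag}(0,\dots,0,m)$, and $m\equiv\det T_j/\det M\not\equiv0$.

Thus the image of $\Pi$ is a line in $W$ tensored with an eigenspace of $\sigma$ for a nontrivial character of a unipotent subgroup. The same holds for $\Pi'$, with the opposite unipotent subgroup. Apply (4) to $W$ and the case $j=1$ to $\sigma$. ∎

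Up to $4t_j$ there are $\lesssim1$ possible values of $c_0$, and the sum of $c_2^{-1/2}$ over squarefull $c_2\le4t_j$ is $\lesssim1$. Also $\kappa_j(c)^{2/j}\lesssim c_1^{-1}c_2^{-1/2}$ in this range when $j\ge2$. Hence
$$\sum_{|c|\le4t_1}\kappa_1(c)\lesssim t_1^{1/2},\qquad \sum_{|c|\le4t_j}\kappa_j(c)^{2/j}\lesssim1\quad(j\ge2).\tag{5}$$

## 4. Proof of Theorem 1

Put $\eta_1=t_1^{-1/2}$, and $\eta_j=t_j^{-1}\theta_j^{1-2/j}$ for $j\ge2$.

**Proposition 4.** Let $\mathcal E\subset\mathcal F_j$ be measurable and stable under all maps $\Lambda\mapsto u_{\mathbf w}(S)\Lambda$. Suppose that for each frame in $\mathcal E$ the lattice $\Lambda_{\mathbf w}$ has at most $Lt_j^{n-j}$ points of norm at most $4R_j$. Then
$$\frac1{V_1\cdots V_j}\int_{\mathcal E}|\varphi_j|^2\lesssim L\,\eta_j\,M_{j-1}.$$

*Proof.* Write $j$-frames as $(\Lambda;\mathbf v,w)$. Let $f=\varphi_j1_{\mathcal E}$, extended by zero to tuples that are not frames. It satisfies (1). Form the Poincaré series
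$$Pf(\Lambda;\mathbf v)=\sum_wf(\Lambda;\mathbf v,w),$$
which is supported on $\mathcal F_{j-1}$.

The function $\varphi_j$ is the average over $S$ of $\varphi_{j-1}(u_{\mathbf v,w}(S)\Lambda;\mathbf v)\,e(-\operatorname{tr}T_jS)$. So (1) and (M1) give $\|f\|^2=(\varphi_j,f)=(\varphi_{j-1},Pf)$. By Cauchy–Schwarz,
$$\|f\|^4\le V_1\cdots V_{j-1}M_{j-1}\|Pf\|^2.\tag{6}$$
Expand
$$\|Pf\|^2=\sum_{|c|\le4t_j}B_c,\qquad B_c=\int_{\mathcal Y_c}f(\Lambda;\mathbf v,w)\overline{f(\Lambda;\mathbf v,w')}.$$
Here $\mathcal Y_c$ consists of the tuples $(\Lambda;\mathbf v,w,w')$ such that $(\Lambda;\mathbf v)$ is a frame and
$$w,w'\in\Lambda\cap\mathbf v^\perp,\qquad |w|,|w'|\le2R_j,\qquad\langle w,w'\rangle=c .$$
We impose no primitivity condition on $w$ or $w'$.

*Counting.* Fix $c$ and $(\Lambda;\mathbf v,w)\in\mathcal E$. Any two possible vectors $w'$ differ by a vector of $\Lambda\cap(\mathbf v,w)^\perp$ of norm at most $4R_j$. So they lie in at most $Lt_j^{n-j}$ classes modulo $\mathbb Z\mathbf v+\mathbb Zw$. Since $|w^*|\ge R_j$, they lie in $\ll Lt_j^{n-j}$ classes modulo $\mathbb Z\mathbf v$. Each of the latter classes contains $\ll\theta_j^{-1}$ of them.

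*First bound for $B_c$.* Let $\tilde f$ be the sum of $f$ over a class $w+\mathbb Z\mathbf v$. For $0\ne x\in\mathbb Z^{j-1}$, the function $f(\Lambda;\mathbf v,w+\sum x_iv_i)$ satisfies (1) with $T_j$ replaced by $T_j[U]$, for some unipotent $U\ne1$. Since $T_j$ is positive definite, $T_j[U]\ne T_j$. By (M1) this function is therefore orthogonal to $f$. Hence $\|\tilde f\|=\|f\|$, where the norm of $\tilde f$ is taken with summation over classes.

The pairing $\langle w,w'\rangle$ depends only on the classes of $w$ and $w'$. Writing $B_c$ in terms of $\tilde f$ and applying Cauchy–Schwarz, we get, for every $c$,
$$B_c\ll Lt_j^{n-j}\|f\|^2.\tag{7}$$

*Second bound for $B_c$.* Let $c\ne0$. With respect to the form $c^{-1}\langle\,,\rangle$, the vectors $\mathbf v,w,w'$ are part of a symplectic basis of $\mathbb R^{2n}$. They therefore define a homomorphism $h\mapsto h_{\mathbf v,w,w'}$ from $H_j$ to $G$. It sends the generators to $u_{\mathbf v,w}(S/c)$ and $u_{\mathbf v,w'}(S/c)$, so it does not depend on the rest of the basis.

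The image fixes $\mathbf v$ and preserves $\mathbb Z\mathbf v+\mathbb Zw+\mathbb Zw'$. Thus
$$h\cdot(\Lambda;\mathbf v,w,w')=(h_{\mathbf v,w,w'}\Lambda;\ \mathbf v,w,w')$$
defines an action of $H_j$ on $\mathcal Y_c$. It moves the lattice and leaves the vectors in place. It preserves the measure, by (M1) applied to the same set without the length conditions.

This action factors through $H_j(\mathbb Z/c)$. By (3) it suffices to check two kinds of elements.

- A generator with $S\equiv0\pmod c$ preserves $\Lambda$, since $S/c$ is integral.
- Let $\gamma\in\mathrm{SL}_2(\mathbb Z)$ with $\gamma\equiv1\pmod c$. The projection of any $x\in\Lambda$ to $\mathbb Rw+\mathbb Rw'$ along $(w,w')^\perp$ lies in $c^{-1}(\mathbb Zw+\mathbb Zw')$. Hence $(\gamma-1)x\in\mathbb Zw+\mathbb Zw'\subset\Lambda$, and $\gamma$ preserves $\Lambda$.

By (1), the functions $f(\Lambda;\mathbf v,w)$ and $f(\Lambda;\mathbf v,w')$ in $L^2(\mathcal Y_c)$ satisfy the hypothesis of Lemma 3. By the count above, their squared norms are $\ll\theta_j^{-1}Lt_j^{n-j}\|f\|^2$. Therefore
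$$B_c\ll\kappa_j(c)\,\theta_j^{-1}Lt_j^{n-j}\|f\|^2.\tag{8}$$

*Conclusion.* By (7) and (8),
$$\|Pf\|^2\ll\frac{LV_j}{t_j}\|f\|^2\sum_{|c|\le4t_j}\min(\theta_j,\kappa_j(c))\lesssim LV_j\eta_j\|f\|^2 .$$
The last step uses (5) and, for $j\ge2$, the inequality $\min(\theta,\kappa)\le\theta^{1-2/j}\kappa^{2/j}$. Insert this in (6). ∎

We apply the proposition in two ways.

First let $j\ge2$. For a frame in $\mathcal F_j$, extend it to an admissible $n$-frame and then to a symplectic basis. This gives a basis of $\Lambda_{\mathbf w}$ with Gram–Schmidt lengths $|w_i^*|^{\pm1}\asymp R_i^{\pm1}$ for $i>j$. So $\Lambda_{\mathbf w}$ has $\ll\prod_{i>j}R_jR_i$ points of norm at most $4R_j$. Taking $\mathcal E=\mathcal F_j$ gives
$$M_j\lesssim\eta_jM_{j-1}\prod_{i>j}\frac{R_i}{R_j}\qquad(2\le j\le n).\tag{9}$$

Next let $j<n$, and let $\mathcal E$ consist of the frames in $\mathcal F_j$ for which $\Lambda_{\mathbf w}$ has no nonzero vector of norm at most $1/R_j$. By self-duality and transference, all successive minima of $\Lambda_{\mathbf w}$ are then $\ll R_j$. Since the covolume is 1, we may take $L\ll1$.

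Every other frame in $\mathcal F_j$ extends to a $(j+1)$-frame with $|w_{j+1}^*|\le1/R_j$ and with $w_{j+1}-w_{j+1}^*$ in the parallelepiped spanned by $\mathbf w$. By (M2), these frames have measure $\ll V_1\cdots V_jR_j^{-2(n-j)}$. Since $\varphi_j$ is bounded,
$$M_j\lesssim\eta_jM_{j-1}+t_j^{-(n-j)}\qquad(1\le j<n).\tag{10}$$

By (10), $M_1\lesssim t_1^{-1/2}$. We now distinguish two cases.

**The case $n\ne3$.** We have $M_2\lesssim t_1^{-1/2}t_2^{-1}$, by (9) if $n=2$ and by (10) if $n\ge4$. For $j\ge3$, the $j-1$ factors $R_i/R_j\le1$ of $\theta_j$ increase with $i$, and $1-\frac2j\ge\frac{j-3}{j-1}$. Therefore
$$\theta_j^{1-2/j}\le\prod_{3\le i<j}R_i/R_j .$$
Multiply the inequalities (9) for $j=3,\dots,n$. These gains exactly cancel the products in (9). By (2),
$$|b(T)|^2\lesssim t_1^{-1/2}(t_2\cdots t_n)^{-1}\asymp t_1^{1/2}d^{-1}\ll d^{-1+\frac1{2n}}.$$

**The case $n=3$.** Using (9) twice,
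$$|b(T)|^2\lesssim t_1^{-1/2}\cdot\frac1{t_2}\Big(\frac{t_3}{t_2}\Big)^{1/2}\cdot\frac1{t_3}\Big(\frac{t_1t_2}{t_3^2}\Big)^{1/6}\asymp d^{-5/6}\Big(\frac{t_1}{t_2}\Big)^{1/2}\le d^{-5/6}.$$

**Fourier–Jacobi norms.** Take $T=m1_n$. The space of 1-frames is the quotient of $G$ by the integral Jacobi group. Put $y=|w_1|^{-2}$. Then $|\varphi_1|^2$ equals $y^ke^{-4\pi my}$ times the Petersson integrand of $f_m$, and the measure is $y^{-n-1}dy$ times the invariant measure in the Jacobi variables. Integrating over $\frac1{4m}\le y\le\frac1m$ and dividing by $V_1=m^n$ gives $M_1\asymp m^{-k}\|f_m\|^2$. Since $M_1\lesssim m^{-1/2}$, Theorem 1 follows. ∎

## 5. Proof of Theorem 2

Put $N=n(n+1)/2$ and $h=\prod_{i<l}R_l/R_i$. We will prove the two bounds
$$|b(T)|^2\ll h^{-1},\tag{11}$$
$$|b(T)|^2\lesssim h^{2+1/n}d^{-(n+1)/10}.\tag{12}$$
Together they give $|b(T)|^{2(3+1/n)}\lesssim d^{-(n+1)/10}$, which is Theorem 2.

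For (11), Parseval's identity at $Y=T^{-1}$ gives
$$\sum_{T'}|a(T')|^2e^{-4\pi\operatorname{tr}T'T^{-1}}\ll d^k .$$
There are at least $h$ integral upper unitriangular matrices $U$ with $|U_{il}|\le R_l/R_i$. The matrices $T[U]$ are distinct, and they satisfy $\operatorname{tr}(T[U]T^{-1})\ll1$ and $|a(T[U])|=|a(T)|$. This proves (11).

For (12) we need the following count.

**Lemma 5.** Let $p\nmid2\det(2T)$ be prime. Let $C,D$ be $n\times n$ matrices over $\mathbb F_p$, with $CD^t$ symmetric and $C$ of corank $s$. The proportion of $S\in\mathrm{Sym}_n(\mathbb F_p)$ satisfying
$$(D-CS)\,T\,(D-CS)^t=T$$
is $\ll_n p^{-\beta_s}$, where $\beta_s=\frac N2-\frac{s(s+1)}4$.

*Proof.* It suffices to show that the Jacobian of this quadratic system has rank at least $\beta_s$ at every solution. Indeed, one can then choose $\lceil\beta_s\rceil$ equations and variables with nonzero minor, in one of $O_n(1)$ ways. After fixing the remaining variables, Bézout's theorem leaves $O_n(1)$ solutions at which this minor is nonzero.

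At a solution, $D_1=D-CS$ is invertible and $\Sigma=D_1^{-1}C$ is symmetric. Up to isomorphisms, the derivative is $S'\mapsto\Sigma S'T+TS'\Sigma$. With $X=TS'T$ and $B=\Sigma T^{-1}$, it becomes the map $X\mapsto BX+XB^t$ on symmetric matrices.

Over $\overline{\mathbb F}_p$, split the underlying space as $E_0\oplus E_1$, where $B$ is nilpotent on $E_0$ and invertible on $E_1$. Let $n_0,n_1$ be the dimensions. The map preserves the following three summands.

- On $\mathrm{Sym}^2E_1$ its eigenvalues are $\lambda_i+\lambda_l$ for $i\le l$, where the $\lambda_i\ne0$ are the eigenvalues of $B$ on $E_1$. At most $n_1^2/4$ of these sums vanish. So the rank is at least $n_1(n_1+1)/4$.
- On $E_0\otimes E_1$ it is invertible, of rank $n_0n_1$.
- On $E_0$ the matrix $B$ has $s$ Jordan blocks, say of sizes $m_i$. The kernel on $\mathrm{Sym}^2E_0$ has dimension
$$\sum_{i<l}\min(m_i,m_l)+\sum_i\lceil m_i/2\rceil\le s(n_0+1)/2 .$$
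So the rank is at least $(n_0-s)(n_0+1)/2\ge\big(n_0(n_0+1)-s(s+1)\big)/4$.

These three lower bounds add up to at least $\beta_s$. ∎

**Proof of (12).** Let $t=(t_1\cdots t_n)^{1/n}$. We may assume that $t$ is large. Choose a prime $p\in[t^{2/5},2t^{2/5}]$ with $p\nmid2\det(2T)$. This is possible because only $O(1)$ primes of that size divide $2\det(2T)$. Put $q=p^2$.

*Step 1: a Poincaré series of level $q$.* Let $\Omega=\{Y:T^{-1}\le Y\le2T^{-1}\}$ and $f(X+iY)=e(\operatorname{tr}TX)1_\Omega(Y)$. Let $\Gamma_\infty$ be the group of integral translations, and let $\Gamma_0(q)\subset\Gamma$ be defined by $C\equiv0\pmod q$. Define the locally finite sum
$$P(Z)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(q)}\Big(\frac{\det(CZ+D)}{|\det(CZ+D)|}\Big)^{-k}f(\gamma Z).$$
We take inner products on $\Gamma_0(q)\backslash\mathbb H_n$ with the measure $(\det Y)^{-n-1}dX\,dY$.

By unfolding, the inner product of $(\det Y)^{k/2}F$ with $P$ has absolute value $\asymp|b(T)|d^{(n+1)/2}$. The squared norm of $(\det Y)^{k/2}F$ is $\ll[\Gamma:\Gamma_0(q)]\ll q^N$. Apply Cauchy–Schwarz and unfold $\|P\|^2$. This gives
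$$|b(T)|^2\ll\frac{q^N}{d^{(n+1)/2}}\sup_{Y\in\Omega}|\widehat P(Y)|,\qquad\widehat P(Y)=\int_{X\bmod1}P(X+iY)e(-\operatorname{tr}TX)\,dX.\tag{13}$$

*Step 2: cancellation at $p$.* Let $\gamma=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\Gamma_0(q)$ and $S\in\mathrm{Sym}_n(\mathbb Z)$. Since $C\equiv0$ and $A^tD\equiv1\pmod{p^2}$, the matrix
$$\begin{pmatrix}1&-ASA^t/p\\0&1\end{pmatrix}\gamma\begin{pmatrix}1&S/p\\0&1\end{pmatrix}$$
lies in $\Gamma_0(q)$. Its bottom row is $(C,D+CS/p)$. So this operation permutes the cosets with a given value of $D\bmod p$, and this value determines $A\bmod p$.

The part of $P$ coming from these cosets is therefore multiplied by $e(\operatorname{tr}(T[A]S)/p)$ under $Z\mapsto Z+S/p$. It contributes nothing to $\widehat P(Y)$ unless $T[A]\equiv T\pmod p$. Equivalently, only cosets with $DTD^t\equiv T\pmod p$ contribute.

We bound the remaining terms in absolute value. Write their bottom rows as $(qC,D)$, so that $(C,D)$ is a coprime symmetric pair. Let $\operatorname{Im}_{C,D}Z$ denote $\operatorname{Im}\gamma Z$ for any $\gamma$ with bottom row $(C,D)$. Then
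$$\operatorname{Im}_{qC,D}Z=q^{-1}\operatorname{Im}_{C,D}(qZ).$$
Write $qX=X'+S$, with $X'$ taken modulo 1 and $S$ integral modulo $q$, and absorb $CS$ into $D$. Lemma 5 gives
$$\widehat P(Y)\ll\int_{X'\bmod1}\ \sum_{(C,D):\ \operatorname{Im}_{C,D}Z'\in q\Omega}p^{-\beta_{s(C)}}\,dX',\qquad Z'=X'+iqY.\tag{14}$$
The sum is over coprime symmetric pairs, and $s(C)$ is the corank of $C$ modulo $p$.

If $(C,D)$ and $(UC,UD)$ both occur in (14), with $U\in\mathrm{GL}_n(\mathbb Z)$, then $(U^{-1})_{il}\ll R_i/R_l$. So each $\mathrm{GL}_n(\mathbb Z)$-class of pairs occurs $\ll h$ times. Every pair that occurs satisfies $|\det(CZ'+D)|\ll1$.

*Step 3: sorting by rank and elementary divisors.* Consider the classes for which $C$ has rank $r=n-s_0$ over $\mathbb Q$ and corank $s=s_0+s_1$ modulo $p$. Put $\sigma=r+1+s_0/2+\varepsilon$. Their contribution to (14) is
$$\ll h\,p^{-\beta_s}\int_{X'\bmod1}\sum_{\text{classes}}|\det(CZ'+D)|^{-\sigma}\,dX'.\tag{15}$$

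We use Siegel's parametrization [M, §11]. The classes of rank $r$ correspond to pairs $(Q,R)$, where $Q$ is a primitive $n\times r$ integer matrix modulo $\mathrm{GL}_r(\mathbb Z)$ and $R\in\mathrm{Sym}_r(\mathbb Q)$. The nonzero elementary divisors $c_1\mid\dots\mid c_r$ of $C$ are those of the sublattice $\{x\in\mathbb Z^r:xR\in\mathbb Z^r\}$. With $\nu(R)=c_1\cdots c_r$,
$$|\det(CZ'+D)|=\nu(R)\,|\det(Z'[Q]+R)| .$$

As $X'$ runs modulo 1, the matrix $X'[Q]$ is uniformly distributed modulo 1. For $\sigma>r$ and $Y_1>0$ one has
$$\int_{\mathrm{Sym}_r(\mathbb R)}|\det(X+iY_1)|^{-\sigma}dX=c_{r,\sigma}(\det Y_1)^{(r+1)/2-\sigma}.$$
Hence the integral in (15) is
$$\ll\sum_Q\det(qY[Q])^{-\frac{n+1}2-\varepsilon}\ \sum_{R\bmod1}\nu(R)^{-\sigma},$$
where $R$ is restricted by the condition that $p$ divides the last $s_1$ of the $c_i$. For $r=0$ both sums equal 1.

*The sum over $Q$.* Put $t_i'=t_i/q$. By Cauchy–Binet,
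$$\det(qY[Q])\gg(t'_{s_0+1}\cdots t'_n)^{-1}\det(Q^tQ).$$
Koecher's series $\sum_Q\det(Q^tQ)^{-z}$ converges for $z>n/2$ [M]. So the sum over $Q$ is $\lesssim(t'_{s_0+1}\cdots t'_n)^{(n+1)/2}$.

*The sum over $R$.* There are $\ll(c_1\cdots c_r)^{\varepsilon/2}\prod_{i<l}c_l/c_i$ sublattices of $\mathbb Z^r$ with given elementary divisors. In an adapted basis one sees that each arises from at most $\prod_ic_i^{r-i+1}$ symmetric matrices $R$ modulo 1. So there are $\ll\prod_ic_i^{i+\varepsilon/2}$ matrices $R$ modulo 1 with given $c_i$. Summing $\prod_i c_i^{i-\sigma+\varepsilon/2}$ over the $c_i$ independently, with the last $s_1$ divisible by $p$, gives
$$\sum_{R\bmod1}\nu(R)^{-\sigma}\ll\prod_{l=1}^{s_1}p^{-l-s_0/2}=p^{-s_1(s+1)/2}.$$

*Step 4: conclusion.* We have $q^Nd^{-(n+1)/2}\asymp(t_1'\cdots t_n')^{-(n+1)/2}$. So (13)–(15) give
$$|b(T)|^2\lesssim h\,p^{-N/2}\max_{s=s_0+s_1\le n}(t_1'\cdots t'_{s_0})^{-\frac{n+1}2}\,p^{\frac{s(s+1)}4-\frac{s_1(s+1)}2}.$$
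Now $t/q\asymp p^{1/2}$, and
$$\Big(\frac{t^{s_0}}{t_1\cdots t_{s_0}}\Big)^{n/2}=\prod_{i\le s_0<l}\frac{R_l}{R_i}\le h .$$
Therefore
$$(t_1'\cdots t'_{s_0})^{-(n+1)/2}\ll h^{1+1/n}p^{-s_0(n+1)/4}.$$
Since $s(s+1)\le s_0(n+1)+2s_1(s+1)$, the maximum above is $\ll h^{1+1/n}$. Finally,
$$p^{-N/2}\asymp t^{-N/5}\asymp d^{-(n+1)/10}.$$
This proves (12), and with it Theorem 2. ∎
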